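\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm, vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newcommand{\1}{\mathbf{1}}
\newcommand{\pp}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[A sharp bound for global solutions]{A sharp bound for all positive global solutions of the energy critical heat equation in $\R^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
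We prove that every nonnegative global solution of $\pp_tu=\Delta u+u^{7/3}$ in $\R^5$ with bounded initial value $u_0$ satisfies
\[
u(x,t)\le C\Big(\|u_0\|_{\infty}^{-\frac13}+\int_0^t (e^{s\Delta}u_0)(x)\,ds\Big)^{-3}
\]
with an absolute constant $C$. No symmetry, decay or finiteness of the energy is assumed. In particular, positive solutions in $\R^5$ never blow up in infinite time. The bound is attained at $x=0$, up to a constant factor and for all $t\ge1$, by every threshold solution whose tail lies strictly below the threshold. This covers oscillating tails and tails of the self-similar size $|x|^{-3/2}$. For tails $|x|^{-\gamma}$ with $\gamma>\frac32$ it reduces to the rates of Fila and King.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
\pp_tu=\Delta u+u^p & \mbox{ in }\R^5\times(0,\infty),\qquad p=\frac73,\\
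u(\cdot,0)=u_0 & \mbox{ in }\R^5,\qquad 0\le u_0\in L^\infty(\R^5).
\end{cases}
\end{equation}
The scaling $u\mapsto r^{3/2}u(rx,r^2t)$ preserves the equation, the dissipation $\iint u_t^2$, and the energy
\[
E(u)=\int_{\R^5}e(u),\qquad e(u)=\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}.
\]
By Caffarelli-Gidas-Spruck \cite{CGS}, every positive classical steady state is one of the bubbles
\[
U_z(x)=\mu^{-\frac32}U\Big(\frac{x-\xi}{\mu}\Big),\qquad z=(\mu,\xi)\in(0,\infty)\times\R^5,\qquad U(x)=15^{\frac34}(1+|x|^2)^{-\frac32}.
\]

Since Fujita \cite{Fujita} it has been known that small localized data give global solutions, while large data lead to blow-up. The two regimes are separated by
\[
\alpha^*(\phi):=\sup\{\alpha\ge0:\ \mbox{the solution with initial value $\alpha\phi$ is global}\},
\]
and $u$ is a \emph{threshold solution} if $\alpha^*(u_0)=1$; see \cite{PQ,QS}. For radial threshold solutions with $|x|^\gamma u_0(x)\to A>0$, formal computations of Fila and King \cite[Conjecture 1.1]{FK} indicate that $\|u(t)\|_\infty$ is asymptotic to a constant multiple of
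\begin{equation}\label{FK}
\begin{cases}
t^{-\frac{3(2-\gamma)}2}, & \frac32<\gamma<2,\\
(\ln t)^{-3}, & \gamma=2,\\
1, & \gamma>2.
\end{cases}
\end{equation}

The work closest to ours is that of Li, Wei, Zhang and Zhou \cite[Theorem 1.1]{LWZZ}. Given a function $\psi_0$ between $D_0\langle x\rangle^{-\gamma}$ and $D_1\langle x\rangle^{-\gamma}$, where $\gamma>\frac32$ and $D_1<2D_0$, they glue a bubble to $e^{t\Delta}\psi_0$ at a large time and obtain a positive solution of the size \eqref{FK}. Harada and Zhang \cite{HZ} constructed such solutions with a center that moves to infinity. Self-similar tails were treated in dimension six by Hisa, Takahashi and Zhanpeisov \cite{HTZ}, by a construction specific to that dimension. In the energy space, Aryan \cite{Aryan} studied the resolution into bubbles, and Kim \cite{Kim} showed that radial $\dot H^1$-bounded solutions carry at most one bubble in dimensions $3$, $4$, $5$. These two works do not determine the scale of the bubble. Positive global solutions can be unbounded in $\R^3$ \cite{DMW}, in $\R^4$ \cite{WZZ}, and in bounded domains of $\R^5$ \cite{CDM}.

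We show that \eqref{FK} is a special case of a single inequality, which holds for every global solution of \eqref{eq}.

\medskip
\noindent\textbf{Notations:}
\begin{itemize}
\item $a\lesssim b$ and $a=O(b)$ mean $|a|\le Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$. In Sections \ref{sec-core}--\ref{sec-upper} the constants are absolute unless we say otherwise. In statements about a given threshold solution they may depend on $u_0$.
\item $\langle x\rangle=(1+|x|^2)^{1/2}$, $Q_r(x,t)=B_r(x)\times(t-r^2,t]$, $Q_r=Q_r(0,0)$, and $\Gamma(x)=(8\pi^2|x|^3)^{-1}$ is the Newtonian kernel.
\item $\eta$ is smooth and radial with $\1_{B_1}\le\eta\le\1_{B_2}$, and $\eta_R=\eta(\cdot/R)$.
\item Solutions are nonnegative, and bounded on compact time intervals. A solution is \emph{entire} if it is defined for all $t\in\R$.
\item For $u_0\not\equiv0$ we set
\[
\Psi(\cdot,t)=e^{t\Delta}u_0,\qquad \ell(x)=\sup\{r>0:\ u_0\le r^{-\frac32}\mbox{ a.e. in }B_r(x)\}\ge\|u_0\|_\infty^{-\frac23}.
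\]
\end{itemize}

\begin{theorem}\label{th1}
There is an absolute constant $C$ with the following property. Let $u_0\not\equiv0$, and suppose that the solution $u$ of \eqref{eq} is global, or merely that $\alpha^*(u_0)\ge1$. Then $u$ is global and
\begin{equation}\label{main}
u(x,t)\le C\Big(\ell(x)^{\frac12}+\int_0^t\Psi(x,s)\,ds\Big)^{-3}\qquad\mbox{for all }x\in\R^5,\ t>0.
\end{equation}
In particular, $\|u(t)\|_\infty\le C\|u(s)\|_\infty$ whenever $t\ge s\ge0$.
\end{theorem}

The second theorem says that \eqref{main} is sharp for a large class of tails. Put
\[
\alpha^*_\infty(u_0)=\lim_{R\to\infty}\alpha^*(u_0\1_{|x|>R})\in[\alpha^*(u_0),\infty].
\]

\begin{theorem}\label{th2}
If $1=\alpha^*(u_0)<\alpha_\infty^*(u_0)$, then
\begin{equation}\label{law}
u(0,t)\sim\|u(t)\|_\infty\sim\Big(1+\int_0^t\Psi(0,s)\,ds\Big)^{-3}\qquad\mbox{for }t\ge1.
\end{equation}
If moreover $\alpha_\infty^*(u_0)=\infty$, then $\|u(t)-U_{z(t)}\|_\infty=o(\mu(t)^{-3/2})$ as $t\to\infty$ for a $C^1$ curve $z=(\mu,\xi)$. This curve converges in $(0,\infty)\times\R^5$ if $\int_0^\infty\Psi(0,s)\,ds<\infty$. Otherwise
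\begin{equation}\label{limit}
\lim_{t\to\infty}\|u(t)\|_\infty^{\frac13}\int_0^t\Psi(0,s)\,ds=\frac{105\pi}{64}.
\end{equation}
\end{theorem}

\begin{remark}\label{rem}
\noindent
\begin{itemize}
\item The function $(\frac32)^{3/2}\langle x\rangle^{-3/2}$ is a supersolution. Hence $\alpha_\infty^*>1$ if $\limsup_{|x|\to\infty}|x|^{3/2}u_0<(\frac32)^{3/2}$, and $\alpha^*_\infty=\infty$ if $u_0=o(|x|^{-3/2})$. For power tails, \eqref{law} is \eqref{FK}.
\item Convex combinations of solutions are supersolutions, so $1/\alpha^*$ is sublinear. If $\alpha_\infty^*(\psi_0)>1$ and $R$ is large, Theorem \ref{th2} therefore applies to $\psi_0\1_{|x|>R}+a\1_{B_R}$ for some $a>0$. Thus all tails allowed in \cite{LWZZ} occur, and the condition $D_1<2D_0$ is not needed.
\item By Theorem \ref{th1}, the lower bound $u_0\gtrsim\langle x\rangle^{-\gamma}$ alone makes \eqref{FK} an upper bound for any global solution, locally uniformly in $x$. At the endpoint, if $u_0\sim\langle x\rangle^{-3/2}$ with any constants, every global solution satisfies $u\sim(\langle x\rangle^2+t)^{-3/4}$. We do not prove convergence to a self-similar profile in this case.
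\item The hypothesis $\alpha_\infty^*>1$ cannot be dropped from Theorem \ref{th2}; see Appendix \ref{app-ex}.
\end{itemize}
\end{remark}

It is observed in \cite[Corollary 1.1]{LWZZ} that each rate $t^{-k}$ with $0\le k\le\frac52$ is realized by a positive global solution. Theorem \ref{th1} and the inequality $u\ge\Psi$ show that no other $k$ is possible. The rate need not be close to a power, however.

\begin{corollary}\label{cor}
Let $\varphi:[1,\infty)\to(0,\infty)$ be nonincreasing, with $\varphi(4t)\gtrsim\varphi(t)\gtrsim t^{-3/4}$. Then there is a threshold solution with $\|u(t)\|_\infty\sim\varphi(t)$ for $t\ge1$.
\end{corollary}

Inequality \eqref{main} is a parabolic relative of Schoen's Harnack inequality (see \cite{LZ}), a form of which was used by Wang and Wei \cite{WW} for finite time blow-up in dimensions $n\ge7$. The main difficulty here is that a solution may contain arbitrarily many bubbles. We first show that an isolated bubble can only spread, whatever surrounds it (Section \ref{sec-mu}). We then bound the energy flux by the dissipation and the mass, with constants independent of the number of bubbles (Section \ref{sec-split}). The two facts give a universal energy bound for bounded entire solutions (Section \ref{sec-entire}), and \eqref{main} follows by rescaling.

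Several ideas come from earlier work. The passage from entire solutions to universal bounds follows Pol\'a\v{c}ik-Quittner-Souplet \cite{PQS}, and the use of times with little dissipation is in the spirit of Quittner \cite{Q21}. The modulation argument is related to \cite{CMR}, and a test function whose tail is independent of the scale also appears in \cite{Kim}. For a fixed number of bubbles, quantitative decompositions are due to \cite{CFM,FG}.

\section{Global solutions and their cores}\label{sec-core}

The following two facts are classical. The first goes back to Weissler \cite{W}, and the second rests on the concave change of unknown of \cite{BCMR}. Proofs are in Appendix \ref{app-basic}.

\begin{lemma}\label{basic}
(i) If $u$ is a solution on $[t,\infty)$, then for all $s,r>0$ and $x\in\R^5$,
\[
e^{s\Delta}u(t)\le s^{-\frac34},\qquad|\nabla e^{s\Delta}u(t)|\lesssim s^{-\frac54},\qquad\int_{B_r(x)}u(t)\lesssim r^{\frac72}.
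\]
(ii) If $0<\lambda<1$ and $u_0/\lambda$ gives a global solution, then $u\le(1-\lambda^{4/3})^{-3/4}\Psi$.
\end{lemma}

Write $z_0=\mu$, $z_i=\xi_i$, and $Z_{i,z}=\pp U_z/\pp z_i$ for $0\le i\le5$. The index $z$ is omitted when $z=(1,0)$. These six functions are orthogonal in $L^2$, and $n_i=\|Z_{i,z}\|_2^2$ does not depend on $z$. One computes
\begin{equation}\label{Z0}
\mu^{-\frac12}Z_{0,z}=\frac32U(0)\frac{|x-\xi|^2-\mu^2}{(|x-\xi|^2+\mu^2)^{5/2}},\qquad n_0=\frac{21\pi^3}{32}U(0)^2.
\end{equation}
The $Z_i$ span the kernel of $\cL=\Delta+pU^{p-1}$ in $\dot H^1$, and $\cL$ has exactly one positive eigenvalue, which is simple \cite{BE}. Let $Y$ be its $L^2$-normalized, exponentially decaying eigenfunction. We use two standard consequences.
\begin{itemize}
\item[(L1)] If $|g|\lesssim U^p$ and $\int gZ_i=0$ for all $i$, then $\cL\phi=g$ has a solution with $|\phi|+\langle x\rangle|\nabla\phi|\lesssim U$.
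\item[(L2)] If $v\in\dot H^1$ and $\int v\eta Z_i=0$ for all $i$, then $\langle\cL v,v\rangle\le-c\|\nabla v\|_2^2+C\langle v,Y\rangle^2$.
\end{itemize}

We call $z=(\mu,\xi)$ a \emph{$\delta$-core} of a function $u\ge0$ if
\begin{equation}\label{core}
|u-U_z|\le\delta U_z\ \mbox{ in }B_{\mu/\delta}(\xi),\qquad\int(u-U_z)Z_{i,z}\,\eta\Big(\frac{x-\xi}\mu\Big)dx=0\quad(0\le i\le5).
\end{equation}
Nothing is required of $u$ outside this ball. We fix a small absolute constant $\ep_0$, put $\delta_0=\ep_0^2$, and say \emph{core} for $\delta_0$-core. Cores have the following properties.
\begin{itemize}
\item[(C1)] If $z\ne z'$ are cores of one function, then $B_{10\mu}(\xi)\cap B_{10\mu'}(\xi')=\emptyset$.
\item[(C2)] Let $u_k\to U_z$ locally uniformly, let $\mathcal K$ be a compact neighborhood of $z$, and let $\delta>0$. For large $k$, $u_k$ has exactly one core in $\mathcal K$. It is a $\delta$-core and tends to $z$.
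\item[(C3)] If $u$ is a solution, a $\delta_0/2$-core of $u(t)$ extends to a $C^1$ curve of cores for nearby times. Along any such curve, $\mu^2|\dot z|\lesssim\|u-U_z\|_{L^2(B_{2\mu}(\xi))}$.
\end{itemize}
Indeed, if the balls in (C1) meet and $\mu'\le\mu$, then $U_{z'}=(1+O(\delta_0))U_z$ in $B_{\mu'}(\xi')$. This makes $|z-z'|/\mu$ small, so $z=z'$ by uniqueness in the implicit function theorem. The same theorem gives existence in (C2) and (C3). A limit of cores in $\mathcal K$ is a core $z'$ of $U_z$; then $U_z$ has its maximum in $B_{\mu'}(\xi')$, so $z'=z$ by (C1). The bound on $\dot z$ follows by differentiating the orthogonality conditions. By (C1), two curves of cores that meet must coincide.

The next lemma uses positivity to control $u$ far away from a core.

\begin{lemma}\label{static}
Let $0\le u\in C^2(\R^5)$ have a core $z$, and put $f=\Delta u+u^p$. For $R\ge2\mu$,
\[
\int_{B_R(\xi)}|u^p-U_z^p|U_z\lesssim\int_{B_{2R}(\xi)}|f|U_z+\mu^{\frac32}R^{-5}\int_{R<|x-\xi|<2R}(u+U_z).
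\]
\end{lemma}

\begin{proof}
We may take $z=(1,0)$. Denote the right-hand side by $S$. Put $v=u-U$ and $\cN=u^p-U^p-pU^{p-1}v$. Then $\cL v=f-\cN$, and $\cN\ge0$ by convexity. If $|\phi|+\langle x\rangle|\nabla\phi|\lesssim U$, integration by parts gives
\[
\int\eta_Rv\,\cL\phi=-\int\eta_R\cN\phi+O(S).
\]
Take $\phi=Z_0$. Since $Z_0\gtrsim U$ outside $B_2$ and $\cN\lesssim\delta_0|v|$ in $B_2$, we get
\[
\int\eta_R\cN U\lesssim S+\delta_0\int\eta_R|v|U^p.
\]
Next take $\phi$ from (L1) with $g=U^p\operatorname{sgn}v-\sum c_i\eta Z_i$, where the constants $c_i=O(1)$ make $g$ orthogonal to the kernel. By \eqref{core}, $\int\eta_R|v|U^p\lesssim S+\int\eta_R\cN U$. For small $\delta_0$ both integrals are therefore $O(S)$. Finally, $|u^p-U^p|U\le\cN U+p|v|U^p$.
\end{proof}

\section{Analysis of $\mu$ and $\xi$}\label{sec-mu}

Let $u$ be a solution, $0<\ep\le\ep_0$ and $0<\delta\le\ep^2$. A curve of $\delta$-cores on $[t_1,t_2]$ is an \emph{$\ep$-step} if $|z(t)-z(t_1)|\le\ep\mu(t_1)$ throughout. The step is \emph{complete} if equality holds at $t_2$. Its duration is arbitrary.

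Normalize a step so that $z(t_1)=(1,0)$, and let $H=U_{(1+2\ep,0)}$. For $|x|\ge10$ and $z$ near $(1,0)$ we have $\pp_\mu\ln U_z\ge1.4$ and $|\nabla_\xi\ln U_z|\le0.4$. Hence $H-U_{z(t)}\sim\ep U$ for $|x|\ge10$, and $u<H$ for $10\le|x|\le1/(2\delta)$. We separate the bubble from its surroundings by setting
\[
\tilde u=u\ \mbox{ in }B_{10},\qquad\tilde u=\min\{u,H\}\ \mbox{ outside }B_{10}.
\]
The surroundings are represented by the bounded solution $b\ge0$ of
\begin{equation}\label{b}
\pp_tb-\Delta b=u^p-\tilde u^p,\qquad b(t_1)=(u-\tilde u)(t_1).
\end{equation}

\begin{lemma}\label{step}
For a normalized $\ep$-step of $\delta$-cores we have $u-\tilde u\le b$ and
\begin{gather}
\mu(t_2)^{\frac12}-1=(c_*+O(\ep))\int_{t_1}^{t_2}b(0,t)\,dt+O(\delta),\qquad c_*=\frac{64}{7\pi U(0)},\label{step1}\\
|\xi(t_2)|\lesssim\ep^2,\qquad\iint_{\{\tilde u<u\}}U^{p+1}\lesssim\delta^2.\label{step2}
\end{gather}
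In particular, $\mu(t_2)\ge1+\ep/2$ if the step is complete.
\end{lemma}

\begin{proof}
The function $\tilde u$ is locally Lipschitz and $0\le\tilde u\lesssim U$. By Kato's inequality, $\m=\pp_t\tilde u-\Delta\tilde u-\tilde u^p$ is a nonnegative measure, supported in $|x|\ge1/(2\delta)$. Testing with a cut-off gives, for any time interval $I$,
\begin{equation}\label{shell}
\m(\{R\le|x|\le2R\}\times I)\lesssim R^2+|I|.
\end{equation}
Put $v=\tilde u-U_{z(t)}$. Then $-CU\le v\le C\ep U$, and
\[
\pp_tv=\cL_zv+\cN+\m-\sum_i\dot z_iZ_{i,z},\qquad\cL_z=\Delta+pU_z^{p-1},\qquad0\le\cN\lesssim U^{\frac13}v^2.
\]
Let $q=\|\nabla v\|_2$, $a=\int|v|U$ and $g=\langle\m,\Gamma\rangle$, the last being a measure in $t$. The relations below hold in the sense of distributions in $t$. They are justified by inserting $\eta_R^2$ and letting $R\to\infty$, using $|v|\lesssim U$ and \eqref{shell}. This also shows that $\int g$ and $\int q^2$ are finite.

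By \eqref{core}, $\|v\|_2^2\lesssim a\lesssim\delta$. Hardy's inequality gives $a\lesssim qR^{1/2}+R^{-1}$ for all $R>0$, so $a\lesssim q^{2/3}$. Together with (C3), we obtain
\begin{equation}\label{small}
a^2\lesssim\delta^{\frac12}q,\qquad|\dot z|+\int|v|\langle x\rangle^{-4}\lesssim q,\qquad\int\cN U\lesssim q^2.
\end{equation}
The coefficients $c_i=\langle v,Z_{i,z}\rangle=O(a)$ satisfy
\begin{equation}\label{ci}
\dot c_i+n_i\dot z_i=\langle\cN+\m,Z_{i,z}\rangle+\langle v,\pp_tZ_{i,z}\rangle=O(q^2+g+qa).
\end{equation}
Let $Y_z$ be the normalized eigenfunction of $\cL_z$, with eigenvalue $\gamma_z\sim1$. Then $c_Y=\langle v,Y_z\rangle=O(a)$ and $\dot c_Y=\gamma_zc_Y+O(q^2+g)$. For a large absolute constant $B$, consider
\[
\mathcal I=\frac12\|v\|_2^2-\sum_i\frac{c_i^2}{2n_i}-Bc_Y^2=O(\delta).
\]
The terms $\dot z_ic_i$ cancel in its derivative. Since $\cN+\m\ge0$ and $v\le C\ep U$, we get from (L2) and \eqref{small}
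\[
\dot{\mathcal I}\le\langle\cL_zv,v\rangle-2B\gamma_zc_Y^2+C\ep(q^2+g)+Cqa^2\le-cq^2+C\ep g.
\]
Thus $\int q^2\lesssim\delta+\ep\int g$.

By \eqref{Z0}, the leading tail of $\mu^{-1/2}Z_{0,z}$ does not depend on $z$, so its time derivative is $O(|\dot z|\langle x\rangle^{-4})$. The same bound holds for $\pp_tZ_{i,z}$ with $i\ge1$. On the support of $\m$ we have $\mu^{-1/2}Z_{0,z}=(12\pi^2U(0)+O(\delta))\Gamma$, and $Z_{i,z}=O(\delta\Gamma)$ for $i\ge1$. So the first equality in \eqref{ci} gives
\[
\frac d{dt}\big(\mu^{-\frac12}c_0+2n_0\mu^{\frac12}\big)=(12\pi^2U(0)+O(\delta))g+O(q^2),\qquad\frac d{dt}(c_i+n_i\xi_i)=O(\delta g+q^2).
\]
Integrating, and noting that $6\pi^2U(0)/n_0=c_*$, we obtain \eqref{step1} with $\int g$ in place of $\int b(0,t)\,dt$. Hence $\int g\lesssim\ep$, $\int q^2\lesssim\ep^2$ and $|\xi(t_2)|\lesssim\ep^2$. On $\{\tilde u<u\}$ we have $v\sim\ep U$ and $|x|\ge1/(2\delta)$, so $U^{p+1}\lesssim\ep^{-2}\delta^2v^2|x|^{-2}$ there. Hardy's inequality completes \eqref{step2}.

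Finally, $b-(u-\tilde u)$ is the heat potential of $\m$. It is nonnegative, and it equals $b$ at $x=0$. If $\Gamma_T$ denotes the integral of the heat kernel over $(0,T)$, then
\[
\int_{t_1}^{t_2}b(0,t)\,dt=\iint\Gamma_{t_2-t}(x)\,d\m,\qquad0\le\Gamma-\Gamma_T\lesssim(|x|^2+T)^{-\frac32}.
\]
Cut the time interval into pieces of length $R^2$ and use \eqref{shell}. The shell $R\le|x|\le2R$ then contributes $O(R^{-1})$ to $\iint(\Gamma-\Gamma_{t_2-t})\,d\m$. Summing over dyadic $R\ge1/(2\delta)$ gives $\int g=\int b(0,t)\,dt+O(\delta)$.
\end{proof}

\begin{proposition}\label{curve}
Every curve of cores on $[t_1,t_2]$ satisfies
\begin{equation}\label{mono}
\mu(t)\le2\mu(t_2),\qquad|\xi(t)-\xi(t_2)|<\mu(t_2).
\end{equation}
If $s(t)>0$ is continuous and $u$ is defined at the times $t-s(t)$, then
\begin{equation}\label{gain}
\int_{t_1}^{t_2}\inf_{B_{\mu(t_2)}(\xi(t_2))}e^{s(t)\Delta}u(t-s(t))\,dt\lesssim\mu(t_2)^{\frac12}+\int_{t_1}^{t_2}\mu(t)^{\frac32}s(t)^{-\frac32}\,dt.
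\end{equation}
\end{proposition}

\begin{proof}
Cut the curve into successive $\ep_0$-steps, all complete except possibly the last. Their initial scales satisfy $\mu_{j+1}\ge(1+\ep_0/2)\mu_j$, and $\xi$ moves by $O(\ep_0^2\mu_j)$ during the $j$-th step. This gives \eqref{mono}.

In a normalized step put $s'=\min\{s,t-t_1\}$. Both $u$ and $b$ are supersolutions of the heat equation, and $u\le b+CU$. Therefore
\[
e^{s\Delta}u(t-s)(0)\le e^{s'\Delta}u(t-s')(0)\le b(0,t)+C(1+s')^{-\frac32}.
\]
By \eqref{step1}, the integral of the right-hand side over the step is $O(1+\int s^{-3/2}dt)$. Rescale and sum the geometric series $\sum\mu_j^{1/2}$.
\end{proof}

Traced backward, a curve of cores stays in a compact set, by \eqref{mono} and the boundedness of $u$. By (C3) it has a limit, and this limit is again a core. We obtain the following continuation principle, in which $u$ is defined on an open time interval containing $[t_1,t_2]$.
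\begin{itemize}
\item[(C4)] A core of $u(t_2)$ extends to a curve of cores on $[t_1,t_2]$, provided that every core reached on the way is a $\delta_0/2$-core.
\end{itemize}

\section{Splitting a solution into bubbles}\label{sec-split}

We begin with a compactness lemma. It assumes no uniform upper bound.

\begin{lemma}\label{compact}
Let $u_k$ be entire solutions with $\int_{B_2}u_k(0)\ge c>0$ and $\iint_{Q_R}(\pp_tu_k)^2\to0$ for every $R$. Then a subsequence converges to a bubble, locally uniformly in $\R^5\times(-\infty,0]$.
\end{lemma}

\begin{proof}
It suffices to prove local boundedness, since any limit is then stationary and nonzero. Fix $R$, and let constants depend on $R$ and $c$. For large $k$ we have $\int_{B_2}u_k(t)\ge c/2$ on any given bounded interval of negative times. Hence $e^\Delta u_k(t-1)\gtrsim1$ in $Q_{R+1}$.

Let $d=R-\max\{|x|,|t|^{1/2}\}$, and suppose that $\max_{\overline{Q_R}}d^6u_k\to\infty$ along a subsequence. Let $(x_k,t_k)$ be a maximum point, $d_k=d(x_k,t_k)$, and $r_k=u_k(x_k,t_k)^{-2/3}$. Then $r_k=o(d_k^4)$, and $u_k\le64r_k^{-3/2}$ in $Q_{d_k/2}(x_k,t_k)$. For any $\tau_k\in[t_k-d_k^2/8,t_k]$, the rescalings of $u_k$ by $r_k$ about $(x_k,\tau_k)$ subconverge to zero or to a bubble. For $\tau_k=t_k$ the limit is a bubble, so $u_k(t_k)$ has a core with $\mu\sim r_k$ and $|\xi-x_k|\lesssim r_k$.

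By \eqref{mono} and the upper bound on $u_k$, these two estimates persist along the backward continuation of the core. By (C2) and (C4), the continuation reaches $t_k-d_k^2/8$ for large $k$. Now \eqref{gain} with $s=1$ gives $d_k^2\lesssim r_k^{1/2}$, a contradiction.
\end{proof}

Arguing by contradiction and using (C2), we deduce the following. For each $\kappa>0$ there are $K\ge10$ and $\nu>0$ such that an entire solution with $\iint_{Q_{Kr}(x,t)}u_t^2\le\nu$ has these two properties.
\begin{itemize}
\item[(D1)] If $(r,x)$ is a core of $u(t)$, then it is a $\delta_0/2$-core.
\item[(D2)] Let $P$ be the cube with center $x$ and side $r$. If the mean of $u(t)$ over $P$ exceeds $\kappa r^{-3/2}/2$, then $u(t)$ has a core $z$ with $\mu+|\xi-x|\le Kr$ and $u(t)\le U_z+\kappa r^{-3/2}$ in $P$.
\end{itemize}
An absolute value of $\kappa$ is fixed in the next proof, and with it $K$ and $\nu$.

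\begin{proposition}\label{split}
Let $u$ be an entire solution. For each $t$, let $U_j=U_{z_j}$, where $z_j$ runs over the cores of $u(t)$ with $\mu_j\le1$ and $|\xi_j|\le3$. Then for $-1\le t\le0$,
\[
\int_{B_1}\Big|\nabla u\otimes\nabla u-\sum_j\nabla U_j\otimes\nabla U_j\Big|+\Big|u^{p+1}-\sum_jU_j^{p+1}\Big|\le\mathcal R(t),
\]
where $\int_{-1}^0\mathcal R\,dt\lesssim\int_{-2}^0\int_{B_{100}}(u_t^2+u^2)$.
\end{proposition}

\begin{proof}
Fix $t$. By (C1) there are finitely many $z_j$. Put $f=u_t$, $A^2=\int_{B_{100}}(f^2+u^2)$, $\sigma=\sum U_j$ and $v=u-\sigma$.

\emph{Step 1: interactions.} Testing the equation with $\eta_{50}$ gives $\int_{B_{50}}u^p\lesssim A$. Hence $\|\Delta u\|_{L^1(B_{50})}\lesssim A$ and $\|\nabla u\|_{L^1(B_{10})}\lesssim A$. The balls $B_{\mu_j}(\xi_j)$ are disjoint, and $u\sim\mu_j^{-3/2}$ on them. So $\sum\mu_j^{3/2}\lesssim A$ and
\[
\sigma\lesssim\Gamma*(\eta_4u^p)=\eta_4u+\Gamma*\big(\eta_4f+2\operatorname{div}(u\nabla\eta_4)-u\Delta\eta_4\big).
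\]
In particular $\|\sigma\|_{L^2(B_{30})}\lesssim A$. Summing Lemma \ref{static} over $j$, with $R=13$, we get
\begin{equation}\label{sum1}
\sum_j\int_{B_{10}}|u^p-U_j^p|U_j\lesssim A^2.
\end{equation}
Let $i\ne j$. By (C1), $U_j\sim U_j(\xi_i)$ and $u\ge2U_j$ in $B_{\mu_i}(\xi_i)$. Since $U_j$ is superharmonic,
\[
\int_{\R^5}U_i^pU_j\lesssim\mu_i^{\frac32}U_j(\xi_i)\lesssim\int_{B_{\mu_i}(\xi_i)}|u^p-U_j^p|U_j.
\]
Thus $\sum_{i\ne j}\int U_i^pU_j\lesssim A^2$, and the function
\[
\mathcal H=\sum_jU_j\Big(|u^p-U_j^p|+\sum_{i\ne j}U_i^p\Big)\qquad\mbox{satisfies}\qquad\int_{B_{10}}\mathcal H\lesssim A^2.
\]
Because $|x|^{-4}*|x|^{-4}=C|x|^{-3}$, we have $\int|\nabla U_j||\nabla\phi|\lesssim\int U_j|\Delta\phi|$ whenever $\phi=\Gamma*(-\Delta\phi)$. Apply this to $\phi=U_i$ and to $\phi=\eta_5(u-U_j)$. In the second case the cut-off terms contribute $O(\mu_j^{3/2}A)$. We obtain
\begin{equation}\label{sum2}
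\sum_{i\ne j}\int|\nabla U_i||\nabla U_j|+\sum_j\int_{B_1}|\nabla U_j||\nabla(u-U_j)|\lesssim A^2.
\end{equation}

\emph{Step 2: the remainder.} Distinguishing the cases $u\le2\sigma$ and $u>2\sigma$, we find
\begin{equation}\label{point}
|v|\Big|u^p-\sum_jU_j^p\Big|\le\mathcal H+2^pv_+^{p+1}.
\end{equation}
Let $1\le r_1<r_2\le2$ and $r_3=(r_1+r_2)/2$. Caccioppoli's inequality for $-\Delta v=u^p-\sum U_j^p-f$ gives
\begin{equation}\label{cacc}
\int_{B_{r_1}}|\nabla v|^2\lesssim(r_2-r_1)^{-2}A^2+\int_{B_{r_3}}v_+^{p+1}.
\end{equation}
We estimate the last term level by level, as in the truncation proof of refined Sobolev inequalities \cite{Ledoux}. Consider the dyadic cubes $P$ that meet $B_2$ and have side $r=4^{-m}\le1/(2K)$. Call $P$ \emph{bad} if $\iint_{Q_{Kr}(x_P,t)}u_t^2>\nu$, where $x_P$ is its center, and let $n(t)$ be the number of bad cubes. For each $r$ these cylinders have bounded overlap. By Fubini's theorem,
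\begin{equation}\label{bad}
\int_{-1}^0n(t)\,dt\le C_\kappa\sum_{m\ge0}4^{-2m}\int_{-2}^0\int_{B_3}u_t^2.
\end{equation}

Now let $r=4^{-m}\le(r_2-r_1)/(2K)$ and $\lambda=\kappa r^{-3/2}=\kappa8^m$. Let $P$ have side $r$ and meet $B_{r_3}$, so that $P\subset B_{r_2}$. Consider the integral of $v^{p+1}$ over $P\cap\{8\lambda<v\le64\lambda\}$. If $P$ is bad, it is at most $C_\kappa$. Otherwise (D2) shows that either $v\le\lambda$ in $P$, or $v\le u\le\lambda$ on at least half of $P$. In both cases Poincar\'e's inequality bounds the integral by
\[
C\lambda^{\frac43}\int_P\min\{(v-\lambda)_+,7\lambda\}^2\le C\kappa^{\frac43}\int_{P\cap\{\lambda<v<8\lambda\}}|\nabla v|^2,
\]
with $C$ independent of $\kappa$. At the lower levels that remain, $v_+^{4/3}\le C_\kappa(r_2-r_1)^{-2}$. Summing over $P$ and $m$, we get
\[
\int_{B_{r_3}}v_+^{p+1}\le C\kappa^{\frac43}\int_{B_{r_2}}|\nabla v|^2+C_\kappa\big((r_2-r_1)^{-2}A^2+n(t)\big).
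\]
Fix $\kappa$ small. Together with \eqref{cacc}, the standard iteration over $r_1<r_2$ yields
\begin{equation}\label{rest}
\int_{B_1}|\nabla v|^2+v_+^{p+1}\lesssim A^2+n(t).
\end{equation}

\emph{Step 3: conclusion.} We have
\[
\nabla u\otimes\nabla u-\sum_j\nabla U_j\otimes\nabla U_j=\nabla v\otimes\nabla v+2\sum_j\nabla U_j\odot\nabla(u-U_j)-\sum_{i\ne j}\nabla U_i\otimes\nabla U_j,
\]
where $\odot$ is the symmetrized product. Also,
\[
u^{p+1}-\sum_jU_j^{p+1}=\sum_jU_j(u^p-U_j^p)+v\Big(u^p-\sum_jU_j^p\Big)+\sum_jU_j^pv.
\]
The last sum is bounded by $\mathcal H$, because $U_j^p|u-U_j|\le U_j|u^p-U_j^p|$. By \eqref{sum1}--\eqref{rest} we may take $\mathcal R=C(A^2+n)$.
\end{proof}

\section{Bounding the energy of entire solutions}\label{sec-entire}

In this section $u$ is a bounded entire solution. For $0<\theta\le1$ let
\[
w=e^{\theta(1-\langle x\rangle)},\qquad\cE(t)=\int w\,e(u),\qquad\cD(t)=\int wu_t^2,\qquad\beta(t)=\int wu.
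\]
The tensor $\mathcal T(u)=\nabla u\otimes\nabla u-e(u)I$ has divergence $u_t\nabla u$, so $\cE'+\cD=\int\mathcal T(u):\nabla^2w$. The tensor $\mathcal T(U)$ is even, divergence free and $O(\langle x\rangle^{-8})$. Its integral and first moments therefore vanish, and
\[
\Big|\int\mathcal T(U_z):F\Big|\lesssim\mu^2\|F\|_{C^2}
\]
for every matrix field $F$. Moreover, $\sum\mu_j^2\lesssim\int_{B_4}u^2$ in Proposition \ref{split}. Split $\nabla^2w$ by a partition of unity subordinate to unit balls, and note that $|\nabla^kw|\lesssim\theta w$ for $1\le k\le4$. Proposition \ref{split} then gives
\begin{equation}\label{flux}
\int_{t-1}^t|\cE'+\cD|\le C_0\theta\int_{t-2}^t\int w(u_t^2+u^2),
\end{equation}
where $C_0\ge1$ does not depend on $\theta$.

We need two more elementary estimates. Let $I=[t_1,t_2]$, and let $0\le\zeta\in C_c^1(I)$ have integral one. Test the equation with $w$ and with $\zeta wu$, and use $u^2\le u+u^p$. This gives
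\begin{gather}
\int_I\int w(u^2+u^p)\lesssim\beta(t_2)+\int_I\beta,\label{mass}\\
\Big|\iint\zeta wu^{p+1}-5\int\zeta\cE\Big|\le C_\zeta\int_I\int wu^2.\label{virial}
\end{gather}
By Lemma \ref{basic}, $\beta\le C_\theta$.

\begin{proposition}\label{energy}
Every bounded entire solution satisfies $\int_\R\int_{\R^5}u_t^2\le C$, with an absolute constant $C$.
\end{proposition}

\begin{proof}
Fix $\theta=1/(4C_0)$. Given $M>0$, let $\Lambda$ be the supremum of $\cE(0)$ over all entire solutions bounded by $M$. By parabolic compactness it is attained by some $u$. We claim that $\Lambda\lesssim1$, uniformly in $M$.

\emph{Step 1: the maximizer dissipates little.} Put $D_n=\int_{-n}^0\cD$ and $S_n=\int_{-n}^0\int wu^2$. Since $\cE(-n)\le\cE(0)$, \eqref{flux} gives
\[
D_n\le\int_{-n}^0|\cE'+\cD|\le\tfrac12D_{n+1}+\tfrac12S_{n+1}.
\]
The sequence $D_n$ grows at most linearly, and $S_{n+1}\le S_n+C$ by \eqref{mass}. Iterating, we find $D_n\le S_n+C$.

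Let $\psi(t)=\int_{B_1}u(t-1)\lesssim1$. The resolvent kernel of $\Delta$ shows that $w\lesssim\int_0^\infty e^{-\theta^2s/4}e^{s\Delta}\1_{B_1}\,ds$. Also $\int u(t)e^{s\Delta}\1_{B_1}\le\psi(t+s+1)$. Hence $\int_{-n}^0\beta\lesssim1+\int_{-n}^0\psi$. Altogether, for every $T>0$,
\begin{equation}\label{clock}
\int_{-T}^0|\cE'|+\int_{-T-2}^0\int w(u_t^2+u^2+u^p)\lesssim1+\int_{-T}^0\psi.
\end{equation}
If $\int_{-\infty}^0\psi\le1$, then $\cE\ge\Lambda-C$ on $(-\infty,0]$, while $\int_{-\infty}^0\int wu^{p+1}\le CM$. In this case \eqref{virial}, applied near $t=-\infty$, gives $\Lambda\lesssim1$. So we may choose $T$ with $\int_{-T}^0\psi=1$. The left-hand side of \eqref{clock} is then $O(1)$, and $\cE\ge\Lambda-C$ on $[-T,0]$.

\emph{Step 2: there are many cores.} Let $\zeta$ be supported in a subinterval of $[-T,0]$ of length at most one. The translates of $u$ are competitors in the definition of $\Lambda$, so \eqref{virial} gives $\int\zeta\int_{B_1(x)}u^{p+1}\lesssim\Lambda+C_\zeta$ for all $x$. It also gives $\iint\zeta wu^{p+1}\ge5\Lambda-C_\zeta$. Since $w$ is integrable, there is an absolute constant $R$, independent of $\zeta$, such that
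\begin{equation}\label{many}
\int\zeta\int_{B_R}u^{p+1}\ge\Lambda-C_\zeta.
\end{equation}
Divide $[-T,0]$ into $3m$ intervals, on each of which $\psi$ has integral $1/(3m)$. Each has length at least $c/m$. If $m$ is a large absolute constant, \eqref{clock} provides three consecutive intervals $I_1,I_2,I_3$, in increasing order, with
\[
\int_{I_1\cup I_2\cup I_3}\int_{B_{R+5}}u_t^2\le\nu.
\]
Take $\zeta$ supported in $I_3$, with $C_\zeta$ absolute. Suppose that $\Lambda$ is large. Apply Proposition \ref{split} to finitely many unit balls covering $B_R$, and use \eqref{clock} and \eqref{many}. At some time in $I_3$, $u$ has at least $c\Lambda$ cores with $\mu\le1$ and $|\xi|\le R+4$. By (C1), $\sum\mu_j^5\lesssim1$. So $J\gtrsim\Lambda$ of these cores have $\mu_j\lesssim\Lambda^{-1/5}$.

\emph{Step 3: they cannot coexist.} By (D1), (C4) and \eqref{mono}, these $J$ cores extend backward through $I_2$ as distinct curves. Apply \eqref{gain} on $I_2$ with $s=1$. For each $j$,
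\[
\frac1{3m}=\int_{I_2}\psi\lesssim\Lambda^{-\frac1{10}}+\int_{I_2}\mu_j^{\frac32}.
\]
For large $\Lambda$ we conclude from (C1) and \eqref{clock} that
\[
\Lambda\lesssim J\lesssim\int_{I_2}\sum_j\mu_j^{\frac32}\lesssim\int_{I_2}\int wu^p\lesssim1.
\]
This proves the claim.

Thus $\cE\le C$ for every bounded entire solution. By \eqref{virial}, $\int_{-2}^2\int w(u^{p+1}+|\nabla u|^2)\lesssim1$. Integrate the inequality $\cE'\le-\frac12\cD+\int w|\nabla u|^2$ between suitable times in $(-2,-1)$ and $(1,2)$. We get $\int_{-1}^1\int_{B_1}u_t^2\lesssim1$. It remains to apply this to all rescalings of $u$.
\end{proof}

\begin{proposition}\label{liouville}
Let $u\not\equiv0$ be a bounded entire solution.
\begin{itemize}
\item[(i)] For some $t_k\to-\infty$, $u(\cdot,t_k+\cdot)$ converges locally uniformly to a bubble.
\item[(ii)] If $\liminf_{t\to\infty}\sup_{B_R}u(t)>0$ for some $R$, then $u$ is a bubble.
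\end{itemize}
\end{proposition}

\begin{proof}
By Proposition \ref{energy}, all limits of $u$ as $t\to\pm\infty$ are stationary. Rescale about a point of $\R^5\times(-\infty,-k]$ where $u$ is at least half of its supremum over that set, and let $k\to\infty$. A subsequence converges to a bubble, so $u$ has cores at arbitrarily negative times. Choose such a time $t_0$ with $\int_{-\infty}^{t_0}\int u_t^2\le\nu$. By (D1), (C4) and \eqref{mono}, every core at a time $t\le t_0$ extends to $-\infty$ within a compact set. This proves (i). Two different curves would give two different cores of one bubble in the limit, by (C1). Hence $u(t)$ has exactly one core for each $t\le t_0$, and its scale is bounded.

For (ii), fix $\theta\in(0,1]$, put $u_L=L^{3/2}u(Lx,L^2t)$, and let $L\to\infty$. Write $\cE_L,\cD_L,\beta_L$ for the corresponding quantities. Then $u_L(-1)\to0$ in $L^1_{\rm loc}$, since otherwise Lemma \ref{compact} would give a core of $u(-L^2)$ of scale comparable to $L$. For $|t|\le3$,
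\[
\|u_L(t)-u_L(-1)\|_2\le L^{-1}\int_{-3L^2}^{3L^2}\|u_t\|_2\,dt\to0,
\]
because $\|u_t\|_2\in L^2(\R)$. With Lemma \ref{basic} we get $\beta_L\to0$ uniformly on $[-3,3]$. By \eqref{mass}, $\int_{-3}^3\int wu_L^2\to0$.

Take $\zeta_-$ supported in $(-2,-1)$ and $\zeta_+$ supported in $(1,2)$, and recall that $E(U)=\frac15\int U^{p+1}$. The dissipation of $u_L$ on $t\le-1$ tends to zero, and there is only one core. So Proposition \ref{split}, summed over unit balls with the weight $w$, and \eqref{virial} give
\[
\int\zeta_-\cE_L\le E(U)+o(1).
\]
The limits of $u$ at $t=+\infty$ form a compact family of bubbles, so \eqref{virial} gives $\int\zeta_+\cE_L\ge E(U)-o(1)$. By \eqref{flux} and Proposition \ref{energy}, $\int_{-1}^1\cD_L\le C\theta+o(1)$. Hence $\iint u_t^2\le C\theta$. As $\theta$ is arbitrary, $u$ is stationary.
\end{proof}

\section{Proving the upper bound}\label{sec-upper}

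We now prove Theorem \ref{th1}. Put $\Phi(x,t)=\ell(x)^{1/2}+\int_0^t\Psi(x,s)\,ds$. It suffices to prove \eqref{main} when $\alpha^*(u_0)>1$. Indeed, if $\alpha^*(u_0)=1$, we apply that case to $\lambda u_0$ and let $\lambda\uparrow1$. By continuous dependence, \eqref{main} holds as long as $u$ exists, and so $u$ is global.

Let $\alpha^*(u_0)>1$. Since $\ell$ is $1$-Lipschitz, Lemma \ref{basic}(i) gives
\begin{equation}\label{holder}
|\Phi(x,t)-\Phi(x',t')|\lesssim|x-x'|^{\frac12}+|t-t'|^{\frac14}.
\end{equation}
For $t\le\ell(x)^2$, splitting the heat integral at distance $\ell(x)$ gives
\[
\Psi(x,t)\le\ell(x)^{-\frac32}+C\Psi(x,2\ell(x)^2)\lesssim\ell(x)^{-\frac32}.
\]
As $\Psi\le t^{-3/4}$ and $\Phi\le\ell^{1/2}+4t^{1/4}$, it follows that $\Psi\Phi^3\lesssim1$. By Lemma \ref{basic}(ii), the supremum of $u\Phi^3$ over $\R^5\times(0,\infty)$ is finite.

Suppose that these suprema tend to infinity along a sequence $u_k$. After translation in space and rescaling, we may assume that
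\[
u_k(0,t_k)=1,\qquad P_k:=\Phi_k(0,t_k)\to\infty,\qquad u_k\Phi_k^3\le2P_k^3.
\]
Let $s_k$ be the first time $t\ge0$ with $\Phi_k(0,t)\ge P_k/2$. By \eqref{holder} and the monotonicity of $\Phi_k$ in $t$,
\begin{equation}\label{128}
u_k\le128\qquad\mbox{for }|x|\le cP_k^2,\quad t>\max\{0,s_k-cP_k^4\}.
\end{equation}
We claim that for any fixed $R$ and $c>0$,
\begin{equation}\label{late}
\tau_k\ge s_k\ \mbox{ and }\ \sup_{B_R}u_k(\tau_k)\ge c\qquad\mbox{imply}\qquad\tau_k\to\infty.
\end{equation}
If $\tau_k$ were bounded along a subsequence, then $\ell_k(0)^{1/2}\ge P_k/2-4\tau_k^{1/4}\to\infty$. The initial values would tend to zero locally uniformly. By \eqref{128} and linear comparison, so would $u_k(\tau_k)$. This proves \eqref{late}. For such times $\tau_k$, the sequence $u_k(\cdot,\tau_k+\cdot)$ subconverges to a nonzero bounded entire solution.

Apply this to $\tau_k=t_k$. By Proposition \ref{liouville}(i) and a diagonal argument, there are $t_k'\in[t_k-P_k,t_k]$ such that a subsequence of $u_k(\cdot,t_k'+\cdot)$ converges to a bubble $U_{z_*}$. By \eqref{holder}, $\Phi_k(0,t_k')\ge\frac34P_k$ for large $k$. From now on constants may depend on $z_*$.

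Continue the core of $u_k(t_k')$ near $z_*$ backward, and let $\tau_k\ge\max\{s_k,1\}$ be any time that it reaches. By \eqref{mono} and \eqref{128}, the curve stays in a fixed compact set. So $\sup_{B_R}u_k(t)\ge c$ on $[\tau_k,t_k']$ for some fixed $R$ and $c$. Every limit of $u_k(\cdot,\tau_k+\cdot)$ is a bubble: this is clear if $t_k'-\tau_k$ stays bounded, and follows from Proposition \ref{liouville}(ii) otherwise. By (C2) and (C4), the curve reaches $\max\{s_k,1\}$ for large $k$. Then $s_k\to\infty$ by \eqref{late}, and so $\Phi_k(0,s_k)=P_k/2$.

Finally, use \eqref{gain} with $s(t)=t$, together with $|\nabla\Psi_k|\lesssim t^{-5/4}$. We obtain
\[
\frac{P_k}4\le\int_{s_k}^{t_k'}\Psi_k(0,t)\,dt\lesssim1+\int_{s_k}^\infty\big(t^{-\frac54}+t^{-\frac32}\big)dt\lesssim1.
\]
This contradiction proves Theorem \ref{th1}. \qed

\section{Properties of threshold solutions}

Let $1=\alpha^*(u_0)<\alpha_\infty^*(u_0)$. By Theorem \ref{th1}, $u$ is global. Choose $R$ and $\lambda\in(0,1)$ with $\alpha^*(u_0\1_{|x|>R})>1/\lambda$, and let $h$ be the solution with initial value $\lambda^{-1}u_0\1_{|x|>R}$. By Lemma \ref{basic}, $h\lesssim\Psi\le t^{-3/4}$. Put
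\begin{equation}\label{y}
y=\frac{(u-\lambda h)_+}{1-\lambda},\qquad\mbox{so that}\qquad u\le\lambda h+(1-\lambda)y,\qquad u^p\le\lambda h^p+(1-\lambda)y^p.
\end{equation}
By Kato's inequality, $y$ is a subsolution of \eqref{eq}. Its initial value vanishes outside $B_R$, so it has Gaussian decay on bounded time intervals. Write $U_r=U_{(r,0)}$. The threshold property enters through the following fact:
\begin{equation}\label{thr}
\mbox{there are no $t,r>0$ such that $y(t)\le U_r$ in all of $\R^5$.}
\end{equation}
Suppose otherwise. Since $\alpha^*(h(t))>1$ and $1/\alpha^*$ is sublinear, we get $\alpha^*(u(t))>1$. On $[0,t]$, the solution with initial value $(1+\ep)u_0$ converges uniformly to $u$ as $\ep\to0$. By linear comparison it is at most $(1+o(1))u$ there. So it is global for small $\ep$, contrary to $\alpha^*(u_0)=1$.

Call $r\ge2R$ \emph{admissible} at time $t$ if $y\le U_r$ on $\{|x|\ge r\}\times[0,t]$. By the comparison principle it is enough to check this on $|x|=r$. The value $U_r(x)$ is strictly increasing in $r$ for $r\le|x|$. Hence the admissible radii form a half-line $[\rho(t),\infty)$, and $\rho$ is nondecreasing and continuous. At the first time when $\rho$ takes a value $r>2R$, the function $y$ touches $U_r$ on $|x|=r$.

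\begin{lemma}\label{rho}
There is $c>0$ such that, for $t\ge1$,
\begin{gather}
c\rho(t)^2\le t/2,\qquad\rho\big(t-c\rho(t)^2\big)\ge\rho(t)/2,\label{slow}\\
u(0,t)\sim\|u(t)\|_\infty\sim\rho(t)^{-\frac32},\qquad y(t)\lesssim U_{\rho(t)}.\label{size}
\end{gather}
\end{lemma}

\begin{proof}
We claim that if $r$ is admissible at $t>0$, then $\frac32r$ is admissible at $t+\tau$, where $\tau=\min\{3t,c_1r^2\}$ and $c_1$ is small. Rescale so that $r=1$. Then $u(t)\lesssim\tau^{-3/4}$ for $|x|\ge1$. Theorem \ref{th1}, started at time $t$, gives $y\lesssim\tau^{-3/4}$ for $|x|\ge\frac98$ at all later times. There $\pp_ty-\Delta y\le C\tau^{-1}y$. Comparison with the heat equation gives
\[
y\lesssim1+\tau^{-\frac34}e^{-c/\tau}\lesssim1\qquad\mbox{on }\{|x|\ge\tfrac54\}\times[t,t+\tau].
\]
A second comparison gives $y\le U+C\tau$ on $|x|=\frac32$. As $U<U_{3/2}$ on this sphere, the claim follows.

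The claim shows that $\bar\rho(t)=\max\{\rho(t),(3t/c_1)^{1/2}\}$ satisfies $\bar\rho(4t)\le2\bar\rho(t)$. So $\rho(t)\lesssim\sqrt t$ for $t\ge1$. If the second inequality in \eqref{slow} failed for a small $c$, the claim would make $\frac34\rho(t)$ admissible at $t$. This proves \eqref{slow}.

Next we show that $\|u(t)\|_\infty\lesssim\rho(t)^{-3/2}$. Since $u$ is bounded, we may assume that $\rho(t)>9\rho(1)$. Rescale so that $\rho(t)=1$. By \eqref{y} and \eqref{slow}, $u(t)\lesssim1$ outside $B_1$. Let $s'<s$ be the first times when $\rho=\frac19$ and $\rho=\frac13$. By \eqref{slow}, the numbers $s'$, $s-s'$ and $t-s$ are bounded below. Theorem \ref{th1}, started at $s'$, gives $u\lesssim1$ for $|x|\ge\frac29$ from then on. At time $s$ we have $u\gtrsim1$ at a point of $|x|=\frac13$, so $\int_{B_1}u(s)\gtrsim1$ by interior gradient estimates. Theorem \ref{th1}, started at $s$, now gives $u(t)\lesssim1$ in $B_1$.

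This also proves that $y\lesssim U_\rho$. By \eqref{thr}, $\sup_{B_\rho}u\gtrsim\rho^{-3/2}$ at every time. Use this at time $t-c\rho(t)^2$, together with the gradient estimate. We find that $u$ has mass at least $c'\rho(t)^{7/2}$ in $B_{2\rho(t)}$ at that time. Comparison with the heat flow gives $u(0,t)\gtrsim\rho(t)^{-3/2}$.
\end{proof}

\begin{lemma}\label{bubble}
Let $\tau_k\to\infty$ and $\tau_k/\rho(\tau_k)^2\to S\in(0,\infty]$. Let $u_k,\Psi_k$ be the rescalings of $u,\Psi$ by $\rho(\tau_k)$ about $(0,\tau_k)$. If $\Psi_k\to0$ locally uniformly for $t>-S$, then a subsequence of $u_k(0)$ converges locally uniformly to a bubble. This bubble belongs to a compact family that depends only on $u_0$, $R$ and $\lambda$.
\end{lemma}

\begin{proof}
The functions $r_k(t)=\rho(\tau_k+\rho(\tau_k)^2t)/\rho(\tau_k)$ are nondecreasing, and $r_k(t)^2\le\max\{4,t/c\}$ by \eqref{slow}. Pass to a pointwise limit $r$, and let $(t_-,\infty)$ be the largest open subinterval of $(-S,\infty)$ on which $r>0$. It contains $0$. For $t>t_-$, \eqref{slow} gives $r\ge r(t)/2$ on $(t-cr(t)^2,t]$. By \eqref{y}, \eqref{size} and interior estimates, $u_k$ subconverges on $(t_-,\infty)$ to a solution $u_\infty$ with
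\[
u_\infty(0,t)\gtrsim r^{-\frac32},\qquad u_\infty+r|\nabla u_\infty|+r^2|\pp_tu_\infty|\lesssim U_r,\qquad r=r(t).
\]
Since $U\in L^2(\R^5)$, the energy of $u_\infty$ is bounded and the energy identity holds. So the total dissipation is finite. Rescale $u_\infty$ by $r(t)$ about $(0,t)$, and let $t\to t_-$ or $t\to\infty$. Every limit is stationary on $(-c/2,0]$ and nonzero, hence a bubble. By dominated convergence, $E(u_\infty(t))\to E(U)$ at both ends. Thus $u_\infty$ is stationary. The displayed bounds at $t=0$ confine it to a compact family.
\end{proof}

Suppose that the hypothesis of Lemma \ref{bubble} holds for all choices of $\tau_k$ in some intervals $I_k$. By (C2) and (C3), $u$ then has a curve of $\delta$-cores on $I_k$, with $\delta\to0$, $\mu\sim\rho$ and $|\xi|\lesssim\rho$. Consider an $\ep$-step of this curve, in the normalized variables of Section \ref{sec-mu}. By \eqref{y} and \eqref{size},
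\[
(\Psi-CU)_+\le u-\tilde u\le\lambda h+CU\1_{|x|\ge1/(2\delta)},\qquad0\le u^p-\tilde u^p\le\lambda h^p+CU^p\1_{\{\tilde u<u\}}.
\]
Insert these bounds in \eqref{b}. Using the equation for $h$ and \eqref{step2}, we get
\begin{equation}\label{twosided}
\int_{t_1}^{t_2}\Psi(0,t)\,dt-\int\min\{\Psi(t_1),CU\}\Gamma\le\int_{t_1}^{t_2}b(0,t)\,dt\le\lambda\int_{t_1}^{t_2}h(0,t)\,dt+O(\delta).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}]
Put $\omega(t)=1+\int_0^t\Psi(0,s)\,ds$. By Theorem \ref{th1} and \eqref{size}, the law \eqref{law} reduces to $\rho\lesssim\omega^2$. If this fails, there are $t_k$ and $r_k$ with $\omega(t_k)^2=o(r_k)$ and $r_k=o(\rho(t_k))$. Fix a large $L$, and let $I_k=\{t:r_k\le\rho(t)\le Lr_k\}$.

For $\tau_k\in I_k$, \eqref{slow} gives $\tau_k\gtrsim r_k^2\to\infty$ and $(t_k-\tau_k)/r_k^2\to\infty$. Since $r_k^{-1/2}\omega(t_k)\to0$, any limit of $\Psi_k$ is a nonnegative caloric function that vanishes at $x=0$. So it is zero, and Lemma \ref{bubble} applies. If $L$ is large, the resulting curve on $I_k$ contains a complete $\ep_0$-step $[t_1,t_2]$. In the original variables, \eqref{step1}, \eqref{twosided} and the parabolic Harnack inequality give
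\[
\ep_0\lesssim\mu(t_1)^{-\frac12}\int_{t_1}^{t_2}\Psi(\xi(t_1),t)\,dt+o(1)\le C_Lr_k^{-\frac12}\int_{t_1}^{t_2}\Psi(0,t+r_k^2)\,dt+o(1)=o(1).
\]
This contradiction proves \eqref{law}.

Now let $\alpha_\infty^*=\infty$. Lemma \ref{basic}(i), applied to large multiples of the tail of $u_0$, gives $\|\Psi(t)\|_\infty=o(t^{-3/4})$ and $\|\nabla\Psi(t)\|_\infty=o(t^{-5/4})$. So Lemma \ref{bubble} applies to every sequence $\tau_k\to\infty$. We obtain a curve $z(t)$ of $\delta(t)$-cores with $\delta(t)\to0$. By \eqref{y} and \eqref{size}, $\|u-U_z\|_\infty=o(\mu^{-3/2})$.

Fix $\ep\le\ep_0$. By Lemma \ref{basic}(ii), we may choose $\lambda=\frac12$ and $R$ so large that $\lambda h\le(1+\ep)\Psi$. This choice affects only the constants in \eqref{size}. Starting from a late time, cut the curve into $\ep$-steps $[t_j,t_{j+1}]$. In \eqref{twosided}, moving the point of evaluation from $\xi(t_j)$ to the origin costs
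\[
\mu(t_j)^{-\frac12}|\xi(t_j)|\int_{t_j}^\infty\|\nabla\Psi\|_\infty\,dt=o(1).
\]
The other errors in \eqref{twosided} also tend to zero. If the starting time is late enough, \eqref{step1} therefore gives
\[
\mu(t_{j+1})^{\frac12}-\mu(t_j)^{\frac12}=(c_*+O(\ep))\int_{t_j}^{t_{j+1}}\Psi(0,t)\,dt+O\big(\ep^2\mu(t_j)^{\frac12}\big)
\]
with absolute constants, whether the step is complete or not. The scales $\mu(t_j)$ grow at least geometrically, with ratio $1+\ep/2$. Summing, we find
\[
(1+O(\ep))\mu(t)^{\frac12}=(c_*+O(\ep))\,\omega(t)+O_\ep(1).
\]
If $\omega\to\infty$, then $\mu^{1/2}/\omega\to c_*$. This is \eqref{limit}, because $U(0)^{1/3}/c_*=105\pi/64$. If $\omega$ is bounded, so is $\mu$. For each $\ep$ there are then only finitely many complete steps, and $z(t)$ converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $a_j=\varphi(4^j)^{-1/3}$, so that $a_j\le a_{j+1}\lesssim a_j\lesssim2^{j/2}$. Let
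\[
\phi=\1_{B_1}+\ep\sum_{j\ge0}(a_{j+1}-a_j)4^{-j}\1_{2^j\le|x|<2^{j+1}},\qquad u_0=\alpha^*(\phi)\phi.
\]
We have $\phi\lesssim\ep|x|^{-3/2}$ outside $B_1$, and $0<\alpha^*(\phi)\le\alpha^*(\1_{B_1})<\infty$. By Remark \ref{rem}, Theorem \ref{th2} applies once $\ep$ is fixed small. The contribution of the $j$-th shell to $\int_0^t\Psi(0,s)\,ds$ is comparable to $a_{j+1}-a_j$ if $4^j\le t$, and is $O(a_{j+1}e^{-4^j/(8t)})$ otherwise. Hence $1+\int_0^t\Psi(0,s)\,ds\sim\varphi(t)^{-1/3}$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{basic}}\label{app-basic}

(i) By Jensen's inequality, $k(\tau)=e^{(s-\tau)\Delta}u(t+\tau)(x)$ satisfies $k'\ge k^p$. Since $k$ is finite on $[0,s]$, we have $k(0)\le(4s/3)^{-3/4}$. The gradient bound follows by writing $e^{s\Delta}=e^{s\Delta/2}e^{s\Delta/2}$, and the bound on balls by taking $s=r^2$.

(ii) Let $\bar u$ be the solution with initial value $u_0/\lambda$, and set
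\[
W=\big(\bar u^{1-p}+(1-\lambda^{p-1})\Psi^{1-p}\big)^{-\frac1{p-1}}.
\]
This is a concave function of $(\bar u,\Psi)$, and its derivative in $\bar u$ is $(W/\bar u)^p$. Hence $\pp_tW-\Delta W\ge W^p$. Since $W(0)=u_0$, we get $u\le W\le(1-\lambda^{4/3})^{-3/4}\Psi$. \qed

\section{A threshold solution with $\alpha_\infty^*=1$}\label{app-ex}

We construct $u_0\lesssim\langle x\rangle^{-3/2}$ with $\alpha^*(u_0)=1$ for which \eqref{law} fails. Let $\phi$ be the multiple of $\1_{1<|x|<2}$ with $\alpha^*(\phi)=1$, and put $\phi_R=R^{-3/2}\phi(\cdot/R)$.

Let $g\ge0$ be bounded and compactly supported with $\alpha^*(g)>1$, and let $0<\lambda<1$. We claim that $\alpha^*(g+\lambda\phi_R)>1$ for large $R$. After slightly increasing $g$ and $\lambda$, it suffices to prove global existence. Let $u_R$, $h_R$, $u_g$ be the solutions with initial values $g+\lambda\phi_R$, $\phi_R$, $g$. By Lemma \ref{basic}(ii), $u_g(T)\le\frac12(1-\lambda)U_{\sqrt T}$ for some large $T$. As $R\to\infty$, $u_R\to u_g$ uniformly on $\R^5\times[0,T]$. The subsolution $y_R=(u_R-\lambda h_R)_+/(1-\lambda)$ therefore has a Gaussian bound on $[0,T]$ that is independent of $R$. So $y_R(T)\le U_{\sqrt T}$ for large $R$. Then $u_R\le\lambda h_R+(1-\lambda)U_{\sqrt T}$ for $t\ge T$, which proves the claim.

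Starting from $g_1=0$, define $g_k=g_{k-1}+(1-\frac1k)\phi_{R_k}$ inductively, with $R_{k}\ge4R_{k-1}$ and $\alpha^*(g_k)>1$. The solution with initial value $g_k$ tends to zero uniformly, and $\int_0^\infty e^{s\Delta}g_k(0)\,ds<\infty$. So at some time $T_k\ge k$ it satisfies
\[
\|u(T_k)\|_\infty\Big(1+\int_0^{T_k}\Psi(0,s)\,ds\Big)^3\le\frac1k.
\]
If the later radii are chosen large enough, the same inequality holds with $2/k$ for the uniform limit $u_0=\lim g_k$. This limit gives a global solution, by Theorem \ref{th1} and continuous dependence. Since $u_0\ge(1-\frac1k)\phi_{R_k}$ for all $k$, we have $\alpha^*(u_0)=\alpha_\infty^*(u_0)=1$.

\end{document}
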